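\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\eps}{\varepsilon}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\centerline{\bf Polylogarithmic independence fools a majority of constant depth circuits}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract.}
Let $p$ be a polynomial of degree $d$ with $1\le |p|\le W$ on the discrete cube. We show that $O(d^4(\log W)^5/\eps^2)$-wise independence fools the sign of $p$ with error $\eps$. Earlier bounds on the cube were at least exponential in $d$. It follows that Braverman's theorem survives the addition of a majority gate: for fixed error, polylogarithmic independence fools every majority of $AC^0$ circuits.

\bigskip

How much independence is needed to fool a polynomial threshold function of degree $d$ on the discrete cube? The question was posed by Diakonikolas, Gopalan, Jaiswal, Servedio and Viola [DGJSV], who treated $d=1$. The case $d=2$ is in [DKN]. In Gaussian space, Kane [K] handled every degree, and the recent preprint [NO] gives a near-optimal bound. But the known passage from Gaussian space to the cube, through regularity and invariance, costs a factor at least exponential in $d$. The generator of Meka and Zuckerman [MZ] has such a cost too. These results are therefore empty once $d$ exceeds a multiple of $\log n$. Generators whose seed length is polynomial in $d$ were found in Gaussian space [OSTK, KM], and the Boolean case is singled out in [KM].

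Degrees beyond $\log n$ are the ones that arise from circuits. Bazzi [Ba] in depth two, and Braverman [Br] in every constant depth, proved that polylogarithmic independence fools $AC^0$. With one majority gate on top, the best generator we know of in the literature has seed length $2^{O(\sqrt{\log N})}$ for size $N$ and fixed error [ST]. Here we obtain a bound that is polynomial in the degree and in the number of binary digits of the polynomial, which is enough for these circuits. We do not remove the dependence on the number of digits; see Theorem 6 and the final remarks.

Let $\Omega=\{-1,1\}^n$, with the uniform probability. A random vector $X$ in $\Omega$ is $k$-wise independent if any $k$ or fewer of its coordinates are jointly uniform. Then $\E P(X)=\E P$ for all polynomials $P$ of degree at most $k$, where $\E P$ is the uniform mean. We say that $X$ fools $f:\Omega\to\mathbb R$ with error $\eps$ if $|\E f(X)-\E f|\le\eps$. Throughout, $d\ge1$, $W\ge2$, $\log$ is to the base 2, and $C,C_1,C_2,\dots$ are absolute constants.

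\head{Theorem:} {\it Let $p$ be a real polynomial of degree at most $d$ such that $1\le|p|\le W$ on $\Omega$. For every $k\ge1$ there are real polynomials $P_-,P_+$ of degree at most $k$ with $P_-\le\sgn p\le P_+$ on $\Omega$ and
$$\E(P_+-P_-)\le \frac{C\,d^2(\log W)^{5/2}}{\sqrt k}.$$
In particular, every $k$-wise independent $X$ fools $\sgn p$ with this error.}

\medskip
This covers every polynomial $p$ with integer coefficients whose absolute values have sum at most $w$, with the convention $\sgn 0=1$. One applies it to $2p+1$, with $W=2w+1$.

Here is our notation. For $T\subset\{1,\dots,n\}$ let $\chi_T(x)=\prod_{i\in T}x_i$. The letter $H$ stands for a finite dimensional complex Hilbert space. A function $f:\Omega\to H$ has an expansion $\sum\hat f(T)\chi_T$, and its degree is the largest $|T|$ that occurs. Let $\cP_j$ be the space of complex functions of degree at most $j$, with $\cP_j=\{0\}$ for $j<0$. Put $\Pi_jf=\sum_{|T|\le j}\hat f(T)\chi_T$. The point $x^Y$ is obtained from $x$ by changing the signs of the coordinates in $Y$. We write $\lambda=\log W$, so that $\lambda\ge1$.

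The plan is to find approximate polynomial inverses of the functions $p-iy$, $y>0$. We start from a smoothness property of bounded rational functions. Its proof is a dimension count, in the tradition of [S, ABFR]. Closely related bounds on influences were recently proved by Grebennikov [G] and, for signs of polynomials, in [OA]. We claim no novelty for the scalar case, but we need vector valued numerators.

\head{Proposition 1:} {\it Let $P:\Omega\to H$ and $Q:\Omega\to\mathbb C\setminus\{0\}$ have degree at most $D$. Assume that $f=P/Q$ satisfies $\|f(x)\|\le1$ on $\Omega$. Then}
$$\sum_T|T|^{1/2}\|\hat f(T)\|^2\le4D.$$

\head{Proof:} For $0\le j\le n$ define a contraction $\Gamma_j:\cP_j\to L_2(\Omega;H)$ by $\Gamma_jg=gf-\Pi_j(gf)$. It vanishes on $Q\cP_{j-D}$, a subspace of $\cP_j$ with the same dimension as $\cP_{j-D}$. The squared Hilbert--Schmidt norm of a contraction is at most its rank, so
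$$\sum_{j=0}^n\|\Gamma_j\|_{HS}^2\le\sum_{j=0}^n(\dim\cP_j-\dim\cP_{j-D})\le D\,2^n.$$
For $|A|\le j$, the number $\|\Gamma_j\chi_A\|_2^2$ is the sum of $\|\hat f(T)\|^2$ over the sets $T$ with $|A\triangle T|>j$. Summing over $A$ and $j$ gives
$$\sum_{j=0}^n\|\Gamma_j\|_{HS}^2=\sum_T\|\hat f(T)\|^2\sum_A\big(|A\triangle T|-|A|\big)_+ .$$
If $T\ne\emptyset$ and $A$ is a uniformly random set, then $\xi=|A\triangle T|-|A|$ is a sum of $|T|$ independent signs. Thus $\E\xi^2=|T|$ and $\E\xi^4\le3|T|^2$. H\"older's inequality gives
$$\E\xi_+=\tfrac12\E|\xi|\ge\tfrac12(\E\xi^2)^{3/2}(\E\xi^4)^{-1/2}\ge\tfrac14|T|^{1/2},$$
and the assertion follows. q.e.d.

\head{Remark:} Two consequences will be used. First, for $m\ge1$,
\begin{equation}\|f-\Pi_mf\|_2^2\le4D/\sqrt m.\end{equation}
Second, call a random set $Y$ {\it $t$-sparse} if the events $\{i\in Y\}$ are independent and each has probability at most $t$. Then $|T\cap Y|$ is odd with probability at most $\min(1,t|T|)\le(t|T|)^{1/2}$. So if $x$ is uniform and independent of $Y$, Parseval's identity gives
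\begin{equation}\E\|f(x)-f(x^Y)\|^2\le16D\sqrt t.\end{equation}

Let $M_S$ be the operator which averages over the coordinates in $S$. For $F:\Omega\to\mathbb C$ put
$$a_S=M_S|F|^2,\qquad v_S=M_S|F-M_SF|^2=a_S-|M_SF|^2.$$
The next statement says that on most small random subcubes a polynomial is close to a constant, in relative mean square. In Gaussian space this is the local hyperconcentration of [OSTK, KM]. On the cube there is a restriction lemma in [KKL], whose dependence on $d$ is not polynomial.

\head{Proposition 2:} {\it Let $F\in\cP_d$ satisfy $1\le|F|\le W$ on $\Omega$. Let $0<s\le1/2$, and let $S$ contain each index independently with probability $s$. Then, for $x$ uniform and independent of $S$,}
$$\E\,\frac{v_S(x)}{a_S(x)}\le C_2\,d^2\lambda\sqrt s.$$

We first treat a pair of points in place of a subcube.

\head{Sublemma:} {\it Let $U:\Omega\to H$ have degree at most $d$, with $1\le\|U(x)\|\le W$ on $\Omega$. If $Y$ is $t$-sparse and independent of the uniform point $x$, then}
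$$\E\,\frac{\|U(x)-U(x^Y)\|^2}{\|U(x)\|^2+\|U(x^Y)\|^2}\le C_1\,d\lambda\sqrt t.$$

\head{Proof:} For $y>0$ and $u\in H$ let
$$\sigma_y(u)=\frac{(yu,\,y^2)}{\|u\|^2+y^2}\in H\oplus\mathbb C.$$
This vector has norm at most 1, so (2) applies to $\sigma_y\circ U$ with $D=2d$. For nonzero vectors $a,b$, the distance between $a/\|a\|^2$ and $b/\|b\|^2$ is $\|a-b\|/(\|a\|\|b\|)$. Hence
$$\|\sigma_y(u)-\sigma_y(u')\|^2=\frac{y^2\|u-u'\|^2}{(\|u\|^2+y^2)(\|u'\|^2+y^2)}.$$
Suppose that $r=\max(\|u\|,\|u'\|)$ lies in $[1,W]$. There is $y=2^j$ with $0\le j\le\lceil\lambda\rceil$ and $r\le y\le2r$. For this $y$ the last fraction is at least $\|u-u'\|^2/(16r^2)$. Therefore
$$\frac{\|u-u'\|^2}{\|u\|^2+\|u'\|^2}\le16\sum_{j=0}^{\lceil\lambda\rceil}\|\sigma_{2^j}(u)-\sigma_{2^j}(u')\|^2.$$
Take $u=U(x)$, $u'=U(x^Y)$, and apply (2) to each of the at most $3\lambda$ terms. q.e.d.

\medskip
We also need two standard forms of Bonami's hypercontractive inequality (see [OD, Chapter 9]). For a real function $g$ on a discrete cube and $0\le r\le1$, one has $\sum r^{|T|}\hat g(T)^2\le\|g\|_{1+r}^2$. For a real $G$ of degree at most $d$ and $q\ge2$, one has $\|G\|_q\le(q-1)^{d/2}\|G\|_2$. With $g=G^2$ they combine to give
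\begin{equation}\sum_T r^{|T|}\,\widehat{G^2}(T)^2\le\|G\|_{2+2r}^4\le e^{4dr}\|G\|_2^4.\end{equation}

\head{Proof of Prop. 2:} We compare the subcube with a cube of dimension $L=8d^2$, obtained by tying its variables together at random. This device is familiar from local testing, cf. [BSS].

Give the indices $i$ independent labels $c(i)\in\{0,1,\dots,L\}$, each nonzero label having probability $s/L$. Let $Y_l$ be the set of indices with label $l$. We may take $S=Y_1\cup\dots\cup Y_L$. For $\omega\in\{-1,1\}^L$, let $\omega x$ be the point with coordinates $\omega_{c(i)}x_i$, where $\omega_0=1$. Write $\E_\omega$ for the uniform mean over $\omega$, and put
$$Bg(x)=\E_\omega\, g(\omega x),\qquad A=B|F|^2,\qquad V=A-|BF|^2.$$

Our first claim is
\begin{equation}\E(V/A)\le2C_1d^2\lambda\sqrt s.\end{equation}
Indeed, $V(x)$ is the variance of $\omega\mapsto F(\omega x)$. The Poincar\'e inequality on $\{-1,1\}^L$ gives
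$$V\le\frac14\sum_{l=1}^LV_l,\qquad\hbox{where}\quad V_l(x)=\E_\omega|F(\omega x)-F(\omega x^{Y_l})|^2.$$
Fix $l\ge1$ and condition on the sets $Y_j$ with $1\le j\le L$, $j\ne l$. Let $U(x)$ be the family of numbers $F(\omega x)$ with $\omega_l=1$, regarded as an element of $L_2(\{-1,1\}^{L-1})$. The function $U$ is determined by the conditioning. It has degree at most $d$, and $1\le\|U\|\le W$. Moreover,
$$V_l(x)=\|U(x)-U(x^{Y_l})\|^2,\qquad 2A(x)=\|U(x)\|^2+\|U(x^{Y_l})\|^2.$$
Conditionally, the indices enter $Y_l$ independently, each with probability either 0 or $(s/L)/(1-s+s/L)\le2s/L$. By the Sublemma, $\E(V_l/A)\le2C_1d\lambda\sqrt{2s/L}$. Summing over $l$ and using $\sqrt{2L}=4d$, we get (4).

Now fix $S$ and the coordinates of $x$ outside $S$, and regard all functions as functions on $\{-1,1\}^S$. Then $a_S$, $v_S$ and $M_SF$ are constants. Let $\E'$ be the mean over the remaining coordinates and their labels. These labels are independent and uniform on $\{1,\dots,L\}$. Our second claim is
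\begin{equation}v_S/a_S\le8\,\E'(V/A).\end{equation}
The operator $B$ multiplies $\chi_T$ by $\E_\omega\prod_{i\in T}\omega_{c(i)}$, which is 0 or 1. The mean of this multiplier over the labels is $\E_\omega\rho^{|T|}$, where $\rho=(\omega_1+\dots+\omega_L)/L$. Thus, for every function $g$ which does not depend on the labels,
\begin{equation}\E'|Bg|^2=\E_\omega\sum_{T\subset S}\rho^{|T|}|\hat g(T)|^2.\end{equation}
The odd moments of $\rho$ vanish, and its even moments of positive order are at most $1/L\le1/8$. So (6) with $g=F$ gives
$$\E'V\ge\tfrac78\,v_S.$$
Next, our choice of $L$ gives $\E_\omega e^{4d|\rho|}\le2e^{8d^2/L}<6$. By (6) and (3) with $r=|\rho|$, every real $G$ of degree at most $d$ satisfies
$$\big(\E'(B|G|^2)^2\big)^{1/2}\le\sqrt6\,\|G\|_2^2.$$
The same holds for complex $G$, by adding the estimates for the real and imaginary parts. Apply this to $F$ and to $F-M_SF$. Since $0\le V\le B|F-M_SF|^2$, we find $\E'A^2\le6a_S^2$ and $\E'V^2\le6v_S^2$. Two applications of Cauchy--Schwarz now yield
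$$\big(\tfrac78v_S\big)^2\le(\E'V)^2\le\E'(V/A)\,\E'(VA)\le6\,v_Sa_S\,\E'(V/A).$$
This proves (5). Averaging (5) and using (4), we obtain the proposition with $C_2=16C_1$. q.e.d.

\medskip
We can now invert $F$ on each subcube by a constant and average over the subcubes. As in [LMN], the averaging makes the high Fourier coefficients exponentially small.

\head{Proposition 3:} {\it Let $F\in\cP_d$ satisfy $1\le|F|\le W$ on $\Omega$. For every integer $m\ge1$ there is $q\in\cP_m$ such that}
$$\|1-Fq\|_2^2\le C_3\,d^2\lambda^{3/2}/\sqrt m.$$

\head{Proof:} If $m<4\lambda$, then $q=0$ will do, provided $C_3\ge2$. Otherwise let $s=2\lambda/m$, take $S$ as in Proposition 2, and put
$$r_S=\overline{M_SF}\,/\,a_S.$$
This function does not depend on the coordinates in $S$. It is a quotient of polynomials of degree at most $2d$, and $|r_S|\le a_S^{-1/2}\le1$. Expanding the square gives
$$M_S|1-Fr_S|^2=1-|M_SF|^2/a_S=v_S/a_S.$$
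Let $r$ be the mean of $r_S$ over the random set $S$. By convexity and Proposition 2,
$$\|1-Fr\|_2^2\le C_2\,d^2\lambda\sqrt{2\lambda/m}.$$
We have $\hat r_S(T)=0$ unless $S\cap T=\emptyset$, an event of probability $(1-s)^{|T|}$. So Cauchy--Schwarz gives $|\hat r(T)|^2\le(1-s)^{|T|}\,\E|\hat r_S(T)|^2$. Sum over $|T|>m$ and apply (1) to each $r_S$:
$$\|r-\Pi_mr\|_2^2\le e^{-sm}\,\frac{8d}{\sqrt m}\le\frac{8d}{W^2\sqrt m}.$$
Since $|F|\le W$, the polynomial $q=\Pi_mr$ satisfies
$$\|1-Fq\|_2^2\le2\|1-Fr\|_2^2+16d/\sqrt m,$$
which is a bound of the required form. q.e.d.

\head{Proof of the Theorem:} If $k<16d$ we take $P_\pm=\pm1$. So assume $k\ge16d$ and let $m=\lfloor k/4\rfloor$. Then $m\ge d$ and $m\ge k/5$. Put $F_y=p-iy$. Since $p$ does not vanish on $\Omega$,
\begin{equation}\sgn p=\frac2\pi\int_0^\infty{\rm Re}\,\frac1{F_y}\,dy.\end{equation}
For each $y>0$ we choose $q_y\in\cP_m$ as follows, and we set $e_y=1-F_yq_y$.

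For $y\le W$, let $q_y$ minimize $\|e_y\|_2$. The minimizer is unique and continuous in $y$, because multiplication by $F_y$ is injective. The modulus of $F_y/\sqrt{1+y^2}$ lies in $[1,W]$, so Proposition 3 gives
\begin{equation}\|e_y\|_2^2\le C_3\,d^2\lambda^{3/2}/\sqrt m\qquad(y\le W).\end{equation}
For $y>W$, let $j=\lfloor m/d\rfloor$ and $q_y=(i/y)\sum_{l=0}^{j-1}(p/(iy))^l$. Then $e_y=(p/(iy))^j$, so that at every point of $\Omega$
\begin{equation}\int_W^\infty|e_y|^2\,\frac{dy}y\le\frac1{2j}\le\frac dm.\end{equation}

One step of Newton's iteration squares the error:
\begin{equation}\frac1{F_y}=q_y(1+e_y)+\frac{e_y^2}{F_y}.\end{equation}
The last term is dominated by a polynomial, because $|F_y|\ge\max(1,y)$. Define
$$P=\frac2\pi\int_0^\infty{\rm Re}\,\big(q_y(1+e_y)\big)\,dy,\qquad Q=\frac2\pi\int_0^\infty|e_y|^2\,\frac{dy}{\max(1,y)}.$$
Both integrals converge absolutely at each point of the finite set $\Omega$, by (7)--(10). The integrands have degree at most $4m\le k$, hence so do $P$ and $Q$. By (7) and (10), $|\sgn p-P|\le Q$ on $\Omega$. By (8) and (9),
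$$\E Q\le(1+\ln W)\,C_3\,d^2\lambda^{3/2}/\sqrt m+d/m.$$
Thus $P_\pm=P\pm Q$ have the required properties. If $X$ is $k$-wise independent, then $\E\sgn p(X)$ and $\E\sgn p$ both lie between $\E P_-$ and $\E P_+$, which gives the last assertion. q.e.d.

\medskip
We turn to circuits. A circuit of size $N\ge2$ and depth $h\ge1$ has at most $N$ gates AND and OR, each with at most $N$ inputs, and at most $h$ of these gates on any path. Negations are free. The inputs are the bits $(1-x_i)/2$, and all values are in $\{0,1\}$.

\head{Corollary:} {\it Let $g_1,g_2,\dots$ be finitely many functions computed by a circuit of size $N$ and depth $h$. Let $w_0,w_1,\dots$ be integers with $\sum|w_j|\le W$, and let $f=\sgn(w_0+\sum w_jg_j)$, where $\sgn0=1$. If $0<\eps<1/2$ and
$$k\ge\eps^{-2}\big(C_4\log(NW/\eps)\big)^{18h+5},$$
then every $k$-wise independent $X$ fools $f$ with error $\eps$.}

\head{Proof:} We use the probabilistic polynomials of [BRS1, T, ABFR], and recall their construction in order to bound their values. Let $u=\lceil6\ln(8N/\eps)\rceil$. Replace an OR gate with inputs $z_i$ by
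$$1-\prod_{l=1}^u\ \prod_{j=0}^{\lceil\log N\rceil}\Big(1-\sum_{i\in I_{lj}}z_i\Big),$$
where $I_{lj}$ contains each input with probability $2^{-j}$, all choices being independent. If all $z_i$ are 0, the value is 0. Suppose that $b\ge1$ of them are 1 and the others 0. For $j=\lceil\log b\rceil$, the sum over $I_{lj}$ equals 1 with probability at least $1/(2e)>1/6$. So the value is 1 except with probability at most $(5/6)^u\le\eps/(8N)$.

Replace negation by $z\mapsto1-z$, treat AND by de Morgan's law, and compose. We obtain random polynomials $G_j$, integer valued on $\Omega$. For each fixed $x$, with probability at least $1-\eps/8$, we have $G_j(x)=g_j(x)$ for all $j$.

Let $\gamma=u(\lceil\log N\rceil+1)$. The $G_j$ have degree at most $\gamma^h$. If the inputs of a gate and their negations are bounded in modulus by $R\ge1$, then its output and the negation of its output are bounded by $(4NR)^\gamma$. By induction $|G_j|\le(4N)^{2\gamma^h}$ on $\Omega$, for every random choice.

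The polynomial $p=1+2(w_0+\sum w_jG_j)$ takes odd integer values, so
$$1\le|p|\le3W(4N)^{2\gamma^h}\quad\hbox{on }\Omega.$$
Since $\gamma=O(\log^2(N/\eps))$, the Theorem shows that $X$ fools every such $\sgn p$ with error $\eps/2$, if $C_4$ is large enough. At every point of $\Omega$, the mean of $\sgn p$ over the random choices is within $\eps/4$ of $f$. Hence $X$ fools $f$ with error $\eps$. q.e.d.

\head{Remark 4:} The exponent of $k$ in the Theorem, and that of $\eps$ in the Corollary, cannot be improved. Let $k$ be even, $n=k+1$ and $p=x_1+\dots+x_n$, so that $W=k+1$. Let $X$ be uniform on $\{x_1\cdots x_n=1\}$. It is $k$-wise independent, and its error on $\sgn p$ is $|\E(x_1\cdots x_n\sgn p)|$. Averaging over $x_n$ first, we see that this equals $2^{-k}\binom k{k/2}$, which is of order $k^{-1/2}$.

\head{Remark 5:} The Theorem extends to an arbitrary function $\varphi:\{-1,1\}^t\to\{-1,1\}$ of the signs of $t$ polynomials $p_1,\dots,p_t$ satisfying its hypotheses. The independence needed is then $(dt\log W)^{O(1)}\,O(\eps^{-2})$. This follows by the argument of [BRS2], which rests on Newman's rational approximation [N]. Let $r$ be the least integer with $3^r\ge4t$, and put
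$$R(u)=\prod_{j=0}^{\lceil\lambda\rceil}(u+2^j)^r,\qquad p=\sum_{\omega\in\{-1,1\}^t}\varphi(\omega)\prod_{l=1}^tR(\omega_lp_l).$$
For $1\le u\le W$ we have $R(u)\ge2$ and $|R(-u)|\le3^{-r}R(u)$, because some $2^j$ lies in $[u,2u]$. Since $(1+3^{-r})^t-1<1/2$, the term with $\omega_l=\sgn p_l$ for all $l$ is at least twice as large in modulus as all the others together. So $\sgn p=\varphi(\sgn p_1,\dots,\sgn p_t)$ and $1\le|p|\le2(3W)^{3rt\lambda}$. The degree of $p$ is at most $3drt\lambda$, and the Theorem applies to $p$.

\medskip
For polynomials with arbitrary real coefficients, the same argument determines the distribution function up to a shift, which can be taken exponentially small in a power of $k/d^4$.

\head{Theorem 6:} {\it Let $p$ be a real polynomial of degree at most $d$ with $|p|\le1$ on $\Omega$. Let $0<\delta\le1/2$, and let $X,X'$ be $k$-wise independent (for instance, one of them uniform). Then for all real $\theta$,}
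$$\PP(p(X)\le\theta)\le\PP(p(X')\le\theta+\delta)+\delta+\frac{C_5\,d^2(\log(1/\delta))^{5/2}}{\sqrt k}.$$

\head{Proof:} We may assume $|\theta|\le1$ and $k\ge16d$. Put $\tilde p=4\delta^{-2}(p-\theta-\delta/2)$ and $W=12\delta^{-2}$, so that $|\tilde p|\le W$. With $F_y=\tilde p-iy$, we replace (7) by
$$\frac2\pi\arctan\tilde p=\frac2\pi\int_1^\infty{\rm Re}\,\frac1{F_y}\,dy.$$
For $y\ge1$ the modulus of $F_y/y$ lies in $[1,2W]$. So (8) holds for $1\le y\le W$ with $\log(2W)$ in place of $\lambda$, while (9) and (10) are unchanged. Define $P$ and $Q$ as before, integrating only over $y\ge1$. Then $|\frac2\pi\arctan\tilde p-P|\le Q$. Consequently the function $\psi=\frac12-\frac1\pi\arctan\tilde p$ satisfies
$$|\E\psi(X)-\E\psi(X')|\le\E Q\le C_5\,d^2(\log(1/\delta))^{5/2}/\sqrt k.$$
Now $\tilde p\le-2/\delta$ where $p\le\theta$, and $\tilde p\ge2/\delta$ where $p>\theta+\delta$. Since $0\le\psi\le1$ and $\pi/2-\arctan u\le1/u$ for $u>0$, it follows that
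$$1_{\{p\le\theta\}}-\delta/2\le\psi\le1_{\{p\le\theta+\delta\}}+\delta/2.$$
Taking means gives the result. q.e.d.

\head{Final Remarks:}

1) A $k$-wise independent vector can be generated explicitly from $O(k\log n)$ random bits. The Corollary therefore gives a pseudorandom generator with seed length $\eps^{-2}(\log(N/\eps))^{O(h)}\log n$ for a majority of at most $N$ functions computed by a circuit of size $N$ and depth $h$.

2) The proof of the Corollary uses only the degree and the size of the values of the probabilistic polynomials. Unlike [Br], it needs neither the switching lemma nor a small circuit which detects the points where the polynomial is wrong. Without the top gate, [Br] has a much better dependence on $\eps$. Remark 4 shows that this advantage must be lost when the gate is added.

3) The Theorem gives a bound polynomial in $d$, $\log n$ and $1/\eps$ whenever the integer coefficients have a number of digits polynomial in $d$ and $\log n$. Some threshold functions of degree $d$ require many more digits. For these we have only Theorem 6. We have not decided whether a bound polynomial in $d$ and $1/\eps$ alone holds for all real coefficients.

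\bigskip
\centerline{\bf References}

\begin{description}
\item[{[ABFR]}] J. Aspnes, R. Beigel, M. Furst and S. Rudich, The expressive power of voting polynomials. Combinatorica 14 (1994) 135--148.

\item[{[BSS]}] M. Bafna, S. Srinivasan and M. Sudan, Local decoding and testing of polynomials over grids. Random Structures Algorithms 57 (2020).

\item[{[Ba]}] L. Bazzi, Polylogarithmic independence can fool DNF formulas. SIAM J. Comput. 38 (2009) 2220--2272.

\item[{[BRS1]}] R. Beigel, N. Reingold and D. Spielman, The perceptron strikes back. Proc. 6th Structure in Complexity Theory Conference (1991) 286--291.

\item[{[BRS2]}] R. Beigel, N. Reingold and D. Spielman, PP is closed under intersection. J. Comput. System Sci. 50 (1995) 191--202.

\item[{[Br]}] M. Braverman, Polylogarithmic independence fools $AC^0$ circuits. J. ACM 57 (2010), article 28.

\item[{[DGJSV]}] I. Diakonikolas, P. Gopalan, R. Jaiswal, R. Servedio and E. Viola, Bounded independence fools halfspaces. SIAM J. Comput. 39 (2010) 3441--3462.

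\item[{[DKN]}] I. Diakonikolas, D. Kane and J. Nelson, Bounded independence fools degree-2 threshold functions. FOCS 2010. arXiv:0911.3389.

\item[{[G]}] A. Grebennikov, Optimal bound for the polynomial Littlewood--Offord problem. arXiv:2610.08708.

\item[{[KKL]}] V. Kabanets, D. Kane and Z. Lu, A polynomial restriction lemma with applications. STOC 2017.

\item[{[K]}] D. Kane, $k$-independent Gaussians fool polynomial threshold functions. arXiv:1012.1614.

\item[{[KM]}] Z. Kelley and R. Meka, Random restrictions and PRGs for PTFs in Gaussian space. arXiv:2103.14134.

\item[{[LMN]}] N. Linial, Y. Mansour and N. Nisan, Constant depth circuits, Fourier transform, and learnability. J. ACM 40 (1993) 607--620.

\item[{[MZ]}] R. Meka and D. Zuckerman, Pseudorandom generators for polynomial threshold functions. arXiv:0910.4122.

\item[{[N]}] D. J. Newman, Rational approximation to $|x|$. Michigan Math. J. 11 (1964) 11--14.

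\item[{[NO]}] Near-optimal independence for fooling Gaussian PTFs. Preprint, arXiv:2612.47788.

\item[{[OD]}] R. O'Donnell, Analysis of Boolean Functions. Cambridge University Press, 2014.

\item[{[OSTK]}] R. O'Donnell, R. Servedio, L.-Y. Tan and D. Kane, Fooling Gaussian PTFs via local hyperconcentration. arXiv:2103.07809.

\item[{[OA]}] OpenAI, Average sensitivity of polynomial threshold functions. Preprint, September 2026, github.com/openai/math.

\item[{[ST]}] R. Servedio and L.-Y. Tan, Luby--Veli\v{c}kovi\'c--Wigderson revisited: improved correlation bounds and pseudorandom generators for depth-two circuits. RANDOM 2018.

\item[{[S]}] R. Smolensky, Algebraic methods in the theory of lower bounds for Boolean circuit complexity. STOC 1987, 77--82.

\item[{[T]}] J. Tarui, Probabilistic polynomials, $AC^0$ functions and the polynomial-time hierarchy. Theoret. Comput. Sci. 113 (1993) 167--183.
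\end{description}

\end{document}
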